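\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\p{\partial}
\def\l{\lambda}
\def\e{\varepsilon}
\def\W{\mathcal W}
\def\T{\mathcal T}
\def\E{\mathcal E}
\def\A{\mathcal A}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Invisibility at finitely many energies]{Invisibility at finitely many energies, $G$-convergence and the necessity of transformation optics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a bounded measurable anisotropic medium which does not scatter $d(d+1)/2$ plane waves at a suitable finite set of energies is the vacuum, up to a bi-Lipschitz change of variables and a Liouville transformation. Three low energies suffice (two if there is no potential), and so do any $CR^{d/2}$ energies of modulus at most $R\ge1$. As applications we characterize $G$-convergence to the vacuum by boundary data in every dimension, and we show, with bounds independent of the contrast, that approximate cloaks at three energies act on waves approximately as changes of variables.
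\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded Lipschitz domain with diameter $L$ and outer normal $\nu$. A \emph{medium} is a triple $m=(\sigma,\rho,q)$ of real $L^\infty$ coefficients, where the matrix $\sigma$ is symmetric and uniformly elliptic and $\operatorname{ess\,inf}\rho>0$. Waves of energy $\l\in\C$ are the $H^1$ solutions of
\begin{equation}\label{eq}
-\nabla\cdot\sigma\nabla u+qu=\l\rho u\quad\text{in }\Omega .
\end{equation}
Let $\ell(m)=\ell_1\le\ell_2\le\dots$ be the Dirichlet eigenvalues. For any other $\l$ the Dirichlet to Neumann map $\Lambda^\l:H^{1/2}(\p\Omega)\to H^{-1/2}(\p\Omega)$ is given by
\[
\langle\Lambda^\l (u|_{\p\Omega}),v|_{\p\Omega}\rangle=E_\l(u,v):=\int_\Omega\sigma\nabla u\cdot\nabla v+(q-\l\rho)uv ,
\]
where $u$ solves \eqref{eq} and $v\in H^1(\Omega)$. All pairings are bilinear. For $K\ge1$, $\A_K$ denotes the class of media with $K^{-1}I\le\sigma\le KI$, $K^{-1}\le\rho\le K$ and $|q|\le K$.

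There is a well known way to imitate the \emph{vacuum} $m_0=(I,1,0)$. Put
\[
\W=\{W\in H^1\cap L^\infty(\Omega):\ W-1\in H^1_0(\Omega),\ \operatorname{ess\,inf}W>0\},
\]
\[
X_*\sigma=\frac{DX\,\sigma\,DX^t}{|\det DX|}\circ X^{-1},\qquad X_*\rho=\frac{\rho}{|\det DX|}\circ X^{-1}.
\]
We call $m$ a \emph{transformation medium} if there are a bi-Lipschitz map $X$ of $\overline\Omega$ onto itself which fixes $\p\Omega$, and $W\in\W$, such that
\begin{equation}\label{transf}
X_*(W^2\sigma)=I,\qquad X_*(W^2\rho)=1,\qquad E_0(W,v)=0\quad\text{for all }v\in H^1(\Omega).
\end{equation}
If $q=0$, the last condition says that $W=1$. The waves in such a medium are the functions $W\cdot(f\circ X)$ with $\Delta f+\l f=0$, so it has the Cauchy data of the vacuum at all energies. Transformation optics \cite{GLU,PSS} lets $X$ degenerate in order to hide an object. The isotropic approximate cloaks of \cite{GKLU} are $G$-approximations of these degenerate media, and Faraco, Kurylev and Ruiz \cite{FKR} showed that their Dirichlet to Neumann maps converge in norm. This paper is about the converse question: must an invisible, or almost invisible, medium be of this kind?

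For smooth coefficients much is known. Data at all energies determine a Riemannian manifold \cite{BK}. Oksanen, Rakesh and Salo \cite{ORS} distinguish a smooth metric from the Euclidean one with finitely many plane waves, used at all frequencies. At zero energy, local rigidity of the Euclidean metric was proved in \cite{MS,Lin} and uniqueness for smooth metrics in \cite{O1}. For measurable coefficients the plane is special. There the static problem is solved in \cite{ALP}, and \cite[Theorem 1.3]{FKR} deduces that weak convergence of Dirichlet to Neumann maps amounts to $G$-convergence up to changes of variables (see also \cite{AC}). In dimension three, uniqueness fails for bounded measurable conductivities \cite{O2}, and so does this equivalence.

We show that the vacuum is nevertheless rigid among all bounded measurable media, in every dimension, and that finitely many waves detect this. For a unit vector $e$ consider the plane waves $C_\l(x\cdot e)$ and $S_\l(x\cdot e)$, where
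\[
C_\l(t)=\cos(\sqrt\l\,t),\qquad S_\l(t)=\sin(\sqrt\l\,t)/\sqrt\l,\qquad S_0(t)=t .
\]
We say that $m$ is \emph{transparent in the direction $e$ at the energy $\l$} if, for each of these two waves $\varphi$, equation \eqref{eq} has a solution with Cauchy data $(\varphi,\p_\nu\varphi)$. When $\l=k^2>0$ and $\R^d\setminus\overline\Omega$ is connected, this means that $e^{ikx\cdot e}$ is not scattered by $m$. Let $\E$ consist of the $d(d+1)/2$ directions $e_i$ and $(e_i+e_j)/\sqrt2$, $i<j$.

\begin{Theorem}\label{main}
There is $C_0=C_0(\Omega,K)$ with the following property. Let $m\in\A_K$ and let $\Sigma\subset\C$ be a set of one of two kinds:
\begin{itemize}
\item[(a)] $\Sigma$ consists of three real numbers $\l_0<\l_1<\l_2$ with $\l_2<\ell(m)$ and $\l_1<\pi^2/L^2$;
\item[(b)] for some $R\ge0$, $\Sigma$ has at least $C_0(1+R)^{d/2}$ points in $\{|\l|\le R\}$.
\end{itemize}
If $m$ is transparent in a direction $e$ at each $\l\in\Sigma$ which is not an eigenvalue, then it is transparent in that direction at all energies. If this holds for every $e\in\E$, then $m$ is a transformation medium.

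When $q=0$ and $0\in\Sigma$ in case {\rm(a)}, no hypothesis is needed at $\l=0$. Thus two nonzero energies suffice.
\end{Theorem}

No smoothness, smallness, sign condition or unique continuation is assumed. For $\sigma=I$ and $q=0$ the proof shows that a single direction forces $\rho=1$. Hence a nontrivial bounded refractive index fails to scatter a given plane wave for at most $C(1+k)^d$ wave numbers below $k$. We refer to \cite{CV,CHLX,HV} for the literature on non-scattering wave numbers.

Behind the theorem is an inequality which holds for every medium. Set
\begin{equation}\label{g}
g_e(\l)=\langle\Lambda^\l e^{ikx\cdot e},e^{-ikx\cdot e}\rangle,\qquad k^2=\l .
\end{equation}
Since $\Lambda^\l$ is symmetric, $g_e(\l)=\langle\Lambda^\l C_\l,C_\l\rangle+\l\langle\Lambda^\l S_\l,S_\l\rangle$, which is meromorphic in $\l$. Transparency at a point $\l$ outside the spectrum gives $g_e(\l)=ik\int_{\p\Omega}e\cdot\nu=0$.

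\begin{Theorem}\label{concave}
For every medium, $g_e$ is concave on the half line $\l<\min\{\ell(m),\pi^2/L^2\}$. Moreover, for energies as in {\rm(a)}, with $\l_1=\theta\l_0+(1-\theta)\l_2$,
\[
\delta_e:=g_e(\l_1)-\theta g_e(\l_0)-(1-\theta)g_e(\l_2)\ge0 .
\]
The number $\sum_{e\in\E}\delta_e$ vanishes if and only if there are a bi-Lipschitz map $X$ of $\overline\Omega$ onto itself fixing $\p\Omega$, a solution $W\in\W$ of \eqref{eq} at $\l=0$, and a constant $\kappa>0$, such that $X_*(W^2\sigma)=\kappa I$ and $X_*(W^2\rho)=\kappa$.
\end{Theorem}

So a single number, computed from the boundary data, decides whether a measurable medium is homogeneous up to gauge.

We now turn to cloaking, where the ellipticity constants must be allowed to degenerate. Fix $\l_0<\l_1<\l_2$ with $\l_1<0$, and a closed ball $B\supset\Omega$ centred at the origin. For a medium with $\ell(m)>\l_2$ let
\[
\e(m)=\max\|\Lambda^{\l_j}\varphi-\p_\nu\varphi\|_{H^{-1/2}(\p\Omega)},
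\]
the maximum being over $j=0,1,2$ and the plane waves $\varphi$ of energy $\l_j$ with directions in $\E$.

\begin{Theorem}\label{cloak}
There is $C$, depending only on $\Omega$, $B$ and the three energies, such that every medium with $\ell(m)>\l_2$ and $\e=\e(m)\le1$ admits $W\in\W$ and $X\in H^1(\Omega;B)$, with $X=\mathrm{id}$ on $\p\Omega$, for which the following holds.

{\rm(i)} For $p\in C^2(B)$ and $1\le i,j\le d$,
\[
\Big|\int_\Omega W^2\rho\,p(X)-\int_\Omega p\Big|+\Big|\int_\Omega W^2\sigma\nabla X_i\cdot\nabla X_j\,p(X)-\delta_{ij}\int_\Omega p\Big|\le C\sqrt\e\,\|p\|_{C^2}.
\]

{\rm(ii)} Let $\l\le\l_1$ and let $f,h\in C^3(B)$ be real solutions of $\Delta f+\l f=\Delta h+\l h=0$. If $u$ solves \eqref{eq} with boundary value $f$, and $v=u/W-f(X)$, then
\[
\int_\Omega W^2(\sigma\nabla v\cdot\nabla v+|\l|\rho v^2)\le C\sqrt\e\,\|f\|_{C^3}^2,
\]
\[
|\langle\Lambda^\l f-\p_\nu f,h\rangle|\le C\sqrt\e\,\|f\|_{C^3}\|h\|_{C^3}.
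\]
\end{Theorem}

Part (i) is an approximate form of the first two identities in \eqref{transf}, with a map $X$ which need not be injective. Part (ii) says that the waves inside are approximately transformed free waves. It also says that near invisibility for finitely many waves spreads, at a H\"older rate, to all smooth free waves of energy at most $\l_1$. The theorem applies to the cloaks of \cite{GKLU,FKR}. In Corollary \ref{contrast} we also bound from below the visibility of a cloak of given contrast. For bounds of a different nature, concerning dispersive cloaks on a frequency band, see \cite{CMW}.

Finally, we obtain a version of \cite[Theorem 1.3]{FKR} in all dimensions when the limit is the vacuum. Here $q=0$, and we say that $(\sigma_n,\rho_n)$ $G$-converges to $(\sigma,\rho)$ if $\sigma_n$ $G$-converges to $\sigma$ and $\rho_n\to\rho$ weakly$^*$ in $L^\infty$.

\begin{Theorem}\label{stab}
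Let $m_n=(\sigma_n,\rho_n,0)\in\A_K$. Let $\Sigma$ consist of two distinct nonzero real numbers below $\min\{K^{-2}\ell(m_0),\pi^2/L^2\}$, or else be a finite set as in {\rm(b)} containing no eigenvalue of $m_0$. The following are equivalent.
\begin{itemize}
\item[(i)] For each $\l\in\Sigma$ and each plane wave $\varphi$ of energy $\l$ with direction in $\E$, $\Lambda_n^\l\varphi$ is defined for large $n$ and tends weakly to $\p_\nu\varphi$.
\item[(ii)] There are $K$-bi-Lipschitz maps $F_n$ of $\overline\Omega$ onto itself, fixing $\p\Omega$, such that $((F_n)_*\sigma_n,(F_n)_*\rho_n)$ $G$-converges to $(I,1)$.
\item[(iii)] For each $\l$ which is not an eigenvalue of $m_0$, $\Lambda_n^\l$ is defined for large $n$ and tends to the map of the vacuum in the weak operator topology.
\end{itemize}
\end{Theorem}

The proofs split a wave into amplitude and phase, and write $g_e$ as a minimum over amplitudes of affine functions of $\l$. This is a boundary value version of the principal eigenvalue formulas of Donsker and Varadhan \cite{DV}, Holland \cite{Ho} and, most closely, Nadin \cite{Na}. The concavity corresponds to the sign of the Burnett coefficient in periodic homogenization \cite{COV}. As in \cite{AC,MS}, the change of variables consists of harmonic coordinates. In the equality case they form a harmonic morphism in the sense of \cite{Fu}, and we have to show that it is injective.

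Let us stress what is not proved. The method uses plane waves, so we do not compare two general media. Nor do we decide whether, for $d\ge3$, the full Dirichlet to Neumann map at one energy characterizes the vacuum among measurable media.

In section 2 we derive the variational formula, and in section 3 we analyze the case of equality, proving Theorem \ref{concave} and case (a) of Theorem \ref{main}. Case (b) is treated in section 4. Sections 5 and 6 contain the proofs of Theorems \ref{cloak} and \ref{stab}.

\section{Plane waves below the spectrum}

For real $\l<\ell(m)$ the form $E_\l$ is coercive on $H^1_0$, so the weak comparison principle holds. Solutions with Lipschitz boundary values are continuous on $\overline\Omega$. If the boundary values are positive, Harnack's inequality shows that the solution is positive on $\overline\Omega$. See \cite[Chapter 8]{GT} for these facts.

Let $\T$ be the algebra $H^1\cap L^\infty(\Omega)$ and let $\T_0=\T\cap H_0^1$. They are dense in $H^1$ and $H^1_0$ respectively. We write $|\xi|_\sigma^2=\sigma\xi\cdot\xi$ and $\|\xi\|_W^2=\int_\Omega W^2|\xi|_\sigma^2$. Given $W\in\W$, let $X=X^W$ solve
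\begin{equation}\label{X}
\nabla\cdot W^2\sigma\nabla X_i=0,\qquad X_i=x_i\ \text{ on }\p\Omega .
\end{equation}
By the maximum principle $X$ takes values in the convex hull of $\overline\Omega$. For $\varphi\in\T$ put
\[
A(\varphi)=E_0(W,W\varphi),\qquad J_i(\varphi)=\int_\Omega W^2\sigma\nabla X_i\cdot\nabla\varphi,
\]
and define the matrix
\[
\Theta_{ij}=W^2(\sigma\nabla X_i\cdot\nabla X_j-\rho\delta_{ij})\in L^1(\Omega).
\]
For a unit vector $e$ we write $X_e=e\cdot X$, $J_e=e\cdot J$, $\Theta_e=\Theta e\cdot e$ and
\[
a(W)=A(1),\qquad b_e(W)=\int_\Omega\Theta_e .
\]
Note that $J_i=0$ on $\T_0$. The product rule gives, for $F,G\in\T$,
\begin{equation}\label{ground}
E_\l(WF,WG)=A(FG)+\int_\Omega W^2(\sigma\nabla F\cdot\nabla G-\l\rho FG).
\end{equation}
Taking $F=f(X)$ with $f\in C^2$, we get for $\varphi\in\T$
\begin{equation}\label{chain}
\begin{aligned}
E_\l(Wf(X),W\varphi)={}&A(\varphi f(X))+\sum_iJ_i(\varphi\,\p_if(X))\\
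&-\int_\Omega\varphi\,\Theta:\nabla^2f(X)-\int_\Omega W^2\rho\,\varphi\,(\Delta f+\l f)(X).
\end{aligned}
\end{equation}
In particular, if $k^2=\l$ and $\varphi\in\T_0$, then
\begin{equation}\label{wave}
E_\l(We^{ikX_e},W\varphi)=A(\varphi e^{ikX_e})+\l\int_\Omega\Theta_e\,\varphi e^{ikX_e}.
\end{equation}
Multiplication by $W$ or by $e^{ikX_e}$ is a bijection of $\T_0$. Therefore $We^{ikX_e}$ solves \eqref{eq} if and only if $A+\l\Theta_e=0$ on $\T_0$.

\begin{Prop}\label{var}
Let $\l<\ell(m)$.

{\rm(i)} For every $W\in\W$,
\[
\mathcal R_e(W,\l):=a(W)+\l b_e(W)-g_e(\l)\ge0,
\]
with equality if and only if $A+\l\Theta_e=0$ on $\T_0$. If $\l=-\mu^2$ with $\mu>0$, and $u_\pm$ are the solutions with boundary values $e^{\pm\mu x\cdot e}$, then
\begin{equation}\label{rem}
\mathcal R_e(W,\l)=\|\nabla z_\pm\|_W^2,\qquad z_\pm=\log(u_\pm/W)\mp\mu X_e\in\T_0 .
\end{equation}

{\rm(ii)} If also $\l<\pi^2/L^2$, equality is attained for some $W\in\W$. For $\l<0$ one can take $W=(u_+u_-)^{1/2}$, and then $u_\pm=We^{\pm\mu X_e}$.
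\end{Prop}

\begin{proof}
(i) Let first $\l=k^2\ge0$. Let $u$ be the solution with boundary value $e^{ikx\cdot e}$ and let $v=We^{ikX_e}$. By \eqref{ground}, $E_\l(v,\bar v)=a(W)+\l b_e(W)$. Since $v-u\in H_0^1$,
\[
E_\l(v,\bar v)=g_e(\l)+E_\l(v-u,\overline{v-u}),
\]
and the claim follows from coercivity and \eqref{wave}.

For $\l=-\mu^2$, apply \eqref{ground} with $F=u_\pm/W$ and $G=1/F$. The function $WG$ has boundary value $e^{\mp\mu x\cdot e}$, so
\[
g_e(\l)=a(W)-\|\nabla z_\pm\pm\mu\nabla X_e\|_W^2-\l\int_\Omega W^2\rho .
\]
The cross term vanishes by \eqref{X}, which gives \eqref{rem}. Equality holds exactly when $u_+=We^{\mu X_e}$, and we use \eqref{wave} again.

(ii) For $\l=0$ take the solution with boundary value $1$. For $\l=-\mu^2$ write $u_\pm=We^{\pm\mu Y}$. Then $W\in\W$, $Y=x\cdot e$ on $\p\Omega$, and
\[
2\mu W^2\sigma\nabla Y=u_-\sigma\nabla u_+-u_+\sigma\nabla u_-
\]
is divergence free. Hence $Y=X_e$.

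For $\l=k^2$ with $0<k<\pi/L$, choose $t_0$ with $|x\cdot e-t_0|\le L/2$ on $\Omega$. The solution $\operatorname{Re}(e^{-ikt_0}u)$ has positive boundary values, so it is positive on $\overline\Omega$. Thus $u=We^{ikY}$ with $W=|u|\in\W$, $Y\in\T$ real and $Y=x\cdot e$ on $\p\Omega$. The field $kW^2\sigma\nabla Y=\operatorname{Im}(\bar u\,\sigma\nabla u)$ is divergence free, so again $Y=X_e$.
\end{proof}

We have shown that
\[
g_e(\l)=\min_{W\in\W}\big(a(W)+\l b_e(W)\big),\qquad \l<\min\{\ell(m),\pi^2/L^2\},
\]
so $g_e$ is concave there. For energies as in (a), let $W$ be a minimizer at $\l_1$. Then
\begin{equation}\label{delta}
\delta_e=\theta\,\mathcal R_e(W,\l_0)+(1-\theta)\,\mathcal R_e(W,\l_2)\ge0 .
\end{equation}
If $\delta_e=0$, then $A+\l_0\Theta_e=A+\l_2\Theta_e=0$ on $\T_0$, that is,
\begin{equation}\label{undist}
A=0\ \text{ on }\T_0,\qquad\Theta_e=0\ \text{ a.e. in }\Omega.
\end{equation}
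We say that the direction $e$ is \emph{undistorted} if \eqref{undist} holds for some $W\in\W$. In that case $We^{ikX_e}$ is a solution for every $k$.

\section{Media which do not distort plane waves}

For $\varphi\in\T$ put $\tilde J_e(\varphi)=J_e(\varphi)-\int_{\p\Omega}\varphi\,e\cdot\nu$.

\begin{Lemma}\label{flux}
Let $e$ be undistorted. If $m$ is transparent in the direction $e$ at one energy $\l$ outside the spectrum, then $A=\tilde J_e=0$ on $\T$, and $m$ is transparent in this direction at all energies.
\end{Lemma}

\begin{proof}
Write $c=C_\l(X_e)$ and $s=S_\l(X_e)$, so that $c^2+\l s^2=1$. By \eqref{chain} and \eqref{undist}, $Wc$ and $Ws$ are solutions. They have the Neumann data of the free waves if and only if
\begin{equation}\label{two}
A(\varphi c)-\l\tilde J_e(\varphi s)=0,\qquad A(\varphi s)+\tilde J_e(\varphi c)=0\qquad(\varphi\in\T).
\end{equation}
At the given energy the Dirichlet problem is uniquely solvable, so \eqref{two} holds. Replace $\varphi$ by $\varphi c$ in the first identity and by $\l\varphi s$ in the second, and add. This gives $A(\varphi)=0$. Then \eqref{two} yields $\tilde J_e(\varphi)=\tilde J_e(\varphi c^2)+\l\tilde J_e(\varphi s^2)=0$. Hence \eqref{two} holds for every $\l$.
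\end{proof}

The next lemma shows that the harmonic coordinates cannot fold. We use two classical results. By the theorem of \v Cernavski\u\i\ and V\"ais\"al\"a, the local topological index of a continuous, discrete and open map from a domain of $\R^d$ into $\R^d$ has constant sign (\cite{V1}, \cite[\S I.4]{Ri}). By Reshetnyak's theorem, a nonconstant quasiregular map is open \cite{Ri}.

\begin{Lemma}\label{liouville}
Let $(\sigma,\rho,0)$ be a medium. Suppose that $X\in H^1(\Omega;\R^d)$ satisfies
\[
\nabla\cdot\sigma\nabla X_i=0,\qquad DX\,\sigma\,DX^t=\rho I,\qquad X=\mathrm{id}\ \text{ on }\p\Omega .
\]
Then $X$, extended by the identity outside $\Omega$, is a bi-Lipschitz homeomorphism of $\R^d$, and $X_*\sigma=\kappa I$, $X_*\rho=\kappa$ in $\Omega$ for some constant $\kappa>0$.
\end{Lemma}

\begin{proof}
The second equation bounds $DX$ and $(DX)^{-1}$ almost everywhere. In particular the extended map is Lipschitz, say with constant $L_X$.

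For open $U\subset\Omega$ let $\pi_U$ be the image under $X$ of the measure $\rho\,dx$ restricted to $U$. If $\psi\in C_c^\infty(\R^d\setminus X(\p U))$, then $1_U\psi(X)$ is a Lipschitz function with compact support in $U$. Using it as a test function,
\[
0=\int_U\sigma\nabla X_i\cdot\nabla(\psi(X))=\int_U\rho\,\p_i\psi(X)=\int\p_i\psi\,d\pi_U .
\]
Thus $\pi_U$ has constant density on each component of $\R^d\setminus X(\p U)$.

\emph{$X$ is discrete on $\Omega$.} Since $\det DX\neq0$ a.e., $\pi_\Omega$ is absolutely continuous by the area formula. The set $\R^d\setminus\p\Omega$ has finitely many components, so the density of $\pi_\Omega$ is bounded. Suppose that $N$ distinct points of $\Omega$ are mapped to $y$. For small $r$, the balls of radius $r$ around them are disjoint and are mapped into $B(y,L_Xr)$. Hence $Nr^d\le Cr^d$, and the fibres are finite.

\emph{$X$ is open on $\Omega$.} Let $U\Subset\Omega$ be a ball centred at $x$, so small that $X(x)\notin X(\p U)$. Let $V$ be the component of $\R^d\setminus X(\p U)$ containing $X(x)$. The set $U\cap X^{-1}(V)$ is open and nonempty, so the constant density of $\pi_U$ on $V$ is positive. Therefore $V\subset X(\overline U)\setminus X(\p U)\subset X(U)$.

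At a point of differentiability with $\det DX\ne0$, the local index is the sign of $\det DX$. So $\det DX$ has one sign a.e.\ in $\Omega$. This sign is positive, because $\int_\Omega\det DX=|\Omega|$. The extended map is therefore quasiregular, and hence open. It has degree one, so it is onto, and by the area formula almost every point has exactly one preimage. An open map with this property is injective. Thus $X$ is a quasiconformal homeomorphism and $X(\Omega)=\Omega$. Its inverse belongs to $W^{1,d}_{loc}$ and has the bounded derivative $(DX)^{-1}\circ X^{-1}$ (see \cite{V2}), so it is Lipschitz.

Finally, $X_*\rho$ is the density of $\pi_\Omega$, which is a constant $\kappa$ on $\Omega$, and $X_*\sigma=(X_*\rho)I$.
\end{proof}

\begin{Prop}\label{rigid}
Suppose that every $e\in\E$ is undistorted. Then there are $X,W,\kappa$ as in Theorem \ref{concave}. If, in addition, $m$ is transparent in some direction $e\in\E$ at an energy outside the spectrum, then $m$ is a transformation medium.
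\end{Prop}

\begin{proof}
Let $W,W'\in\W$ be the amplitudes in \eqref{undist} for two directions. Both solve \eqref{eq} at $\l=0$. By \eqref{ground}, $r=W'/W$ solves $\nabla\cdot W^2\sigma\nabla r=0$ with boundary value $1$, so $W'=W$. Hence the same $W$ and $X$ serve for all $e\in\E$, and $\Theta=0$ by polarization. The first claim follows from Lemma \ref{liouville}, applied to $(W^2\sigma,W^2\rho)$.

Under the additional hypothesis, Lemma \ref{flux} gives $A=0$ on $\T$. This is the last condition in \eqref{transf}. The same lemma gives
\[
\kappa|\Omega|=\int_\Omega W^2\rho=J_e(X_e)=\int_{\p\Omega}(x\cdot e)(e\cdot\nu)=|\Omega|,
\]
so $\kappa=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{concave} and of Theorem \ref{main} in case {\rm(a)}]
The concavity and the inequality $\delta_e\ge0$ were proved in section 2. If $\sum_e\delta_e=0$, every $e\in\E$ is undistorted and Proposition \ref{rigid} applies. Conversely, given $X,W,\kappa$ as in Theorem \ref{concave}, the map $X$ solves \eqref{X} and \eqref{undist} holds. By Proposition \ref{var}, $g_e(\l)=a(W)$ for all $\l<\ell(m)$, so $\delta_e=0$.

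In case (a) of Theorem \ref{main} we have $g_e=0$ on $\Sigma$. If $q=0$, then $g_e(0)=\langle\Lambda^01,1\rangle=0$ holds without any hypothesis. Thus $\delta_e=0$ and $e$ is undistorted. Lemma \ref{flux} and Proposition \ref{rigid} finish the proof.
\end{proof}

\section{General energies}

Above the spectrum there is no variational principle. Instead we show that the size of $g_e$ in any disc is controlled \emph{linearly} by three of its Taylor coefficients at one negative energy. This bounds the number of its zeros.

In this section $m\in\A_K$, and $c,C$ denote positive constants depending only on $\Omega$ and $K$. Put $\l_*=-\mu^2=-(K^2+1)$. Then $\rho\le q-\l_*\rho\le C$. By the min-max principle and Weyl's law for the Laplacian,
\begin{equation}\label{weyl}
\tau_i:=\ell_i-\l_*\ge\max\{1,c\,i^{2/d}\}.
\end{equation}
Fix $e$, and let $u_\pm=We^{\pm\mu X_e}$ be given by Proposition \ref{var}(ii) at the energy $\l_*$. Thus
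\begin{equation}\label{base}
A=-\l_*\Theta_e\ \text{ on }\T_0,\qquad g_e(\l_*)=a(W)+\l_*b_e(W).
\end{equation}

\begin{Prop}\label{doubling}
There is $C_1=C_1(\Omega,K)$ with the following property. Let $\zeta_1,\dots,\zeta_N$ be distinct points of $\{|\l|\le R\}$ which are not eigenvalues, and let $N\ge C_1(1+R)^{d/2}$. Then
\[
S:=|g_e(\l_*)|+|b_e(W)|+\|\Theta_e\|_{H^{-1}(\Omega)}^2\le C'\max_j|g_e(\zeta_j)|,
\]
where $C'$ depends only on $\Omega$, $K$, $R$ and the points $\zeta_j$.
\end{Prop}

\begin{proof}
\emph{Step 1: multipliers.} The maximum principle gives $u_\pm\le C$. Since
\[
\nabla\cdot\sigma\nabla(-\log u_\pm)\ge-(q-\l_*\rho)\ge-C,
\]
we also have $u_\pm\ge c$ by \cite[Theorem 8.16]{GT}. Testing the equation with $\varphi^2u_\pm$ gives the Caccioppoli inequality
\[
\int_\Omega\varphi^2|\nabla u_\pm|^2\le C\int_\Omega|\nabla\varphi|^2,\qquad\varphi\in H^1_0\ \text{ real}.
\]
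Now $W$ and $X_e$ are smooth functions of $(u_+,u_-)$. Hence multiplication by $W^{\pm1}$ and by $e^{ikX_e}$, $k\in\C$, is bounded on $H^1_0$, with norms at most $C$ and $Ce^{C|k|}$ respectively. Moreover $\varphi\mapsto\Theta_e\varphi$ is bounded from $H_0^1$ to $L^1$. In particular $\Theta_e\in H^{-1}$, and
\begin{equation}\label{F}
F_\pm:=W^{-1}e^{\pm ikX_e}\Theta_e\quad\text{satisfies}\quad\|F_\pm\|_{H^{-1}}\le Ce^{C|k|}\|\Theta_e\|_{H^{-1}} .
\end{equation}

\emph{Step 2: a formula for $g_e$.} Let $\l=k^2=\l_*+t$ lie outside the spectrum, and let $G_\l:H^{-1}\to H_0^1$ be the inverse of the operator defined by $E_\l$. Put $v_\pm=We^{\pm ikX_e}$. By \eqref{wave} and \eqref{base},
\[
E_\l(v_\pm,\psi)=t\langle F_\pm,\psi\rangle,\qquad\psi\in H_0^1 .
\]
So $v_+-tG_\l F_+$ is the solution with boundary value $e^{ikx\cdot e}$. We pair it with $v_-$. By \eqref{ground}, $E_\l(v_+,v_-)=a(W)+\l b_e(W)$, and therefore
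\begin{equation}\label{taylor}
g_e(\l_*+t)=g_e(\l_*)+t\,b_e(W)-t^2h(t),\qquad h(t)=\langle F_-,G_\l F_+\rangle .
\end{equation}

We claim that
\begin{equation}\label{h0}
h(0)\ge c\|\Theta_e\|^2_{H^{-1}} .
\end{equation}
Take $ik=\mu$, so that $F_\pm=W^{-2}u_\pm\Theta_e$, and write $G_{\l_*}F_+=u_+\varphi$ with $\varphi\in H_0^1$ real. Since $u_+u_-=W^2$,
\[
E_{\l_*}(u_+\varphi,u_-\chi)=\int_\Omega\Theta_e\chi\qquad(\chi\in H_0^1).
\]
This gives $\|\Theta_e\|_{H^{-1}}\le C\|\nabla\varphi\|_{L^2}$, and also
\[
h(0)=\int_\Omega\Theta_e\varphi=E_{\l_*}(u_+\varphi,u_-\varphi).
\]
For real $\chi\in\T_0$, \eqref{ground} and \eqref{base} give
\[
E_{\l_*}(u_+\chi,u_-\chi)=A(\chi^2)+\l_*\int_\Omega\Theta_e\chi^2+\|\nabla\chi\|_W^2=\|\nabla\chi\|_W^2 .
\]
By Step 1 this extends to $\chi\in H_0^1$. Thus $h(0)=\|\nabla\varphi\|_W^2$, and \eqref{h0} follows.

\emph{Step 3: removing the poles.} Let $T=R+K^2+1$ and
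\[
P(t)=\prod_{\tau_i\le8T}(1-t/\tau_i),\qquad H(t)=P(t)\,g_e(\l_*+t).
\]
By \eqref{weyl}, $P$ has at most $CT^{d/2}$ factors, and
\[
\sum_{\tau_i\le8T}\log\Big(1+\frac{4T}{\tau_i}\Big)\le T^{d/2}\int_0^C\log(1+Cy^{-2/d})\,dy\le CT^{d/2}.
\]
The eigenfunctions form an orthogonal basis of $H_0^1$ for the inner product $E_{\l_*}$. In this basis $G_\l=\operatorname{diag}\big((1-t/\tau_i)^{-1}\big)G_{\l_*}$. Hence $P(t)G_\l$ and $H$ are holomorphic for $|t|<8T$, and $|P(t)|+\|P(t)G_\l\|\le e^{CT^{d/2}}$ for $|t|\le4T$. Since $|k|\le C\sqrt T$ there, \eqref{F} and \eqref{taylor} give the first of the inequalities
\begin{equation}\label{MS}
\max_{|t|\le4T}|H|\le MS,\qquad S\le M\max_{|t|=1/2}|H|,\qquad M=e^{CT^{d/2}} .
\end{equation}
For the second, note that $g_e(\l_*+t)$ is holomorphic for $|t|<1$. By \eqref{taylor} and \eqref{h0}, its first three Taylor coefficients bound $S$. Now use Cauchy's estimates, together with the bound $|1-t/\tau_i|\ge1/2$ for $|t|=1/2$.

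\emph{Step 4: interpolation.} The points $t_j=\zeta_j-\l_*$ lie in $\{|t|\le T\}$. Let $Q$ be the Lagrange polynomial of $H$ at these points. For $|t|\le T$,
\[
|H(t)-Q(t)|=\Big|\frac1{2\pi i}\int_{|s|=4T}\frac{H(s)}{s-t}\prod_{j=1}^N\frac{t-t_j}{s-t_j}\,ds\Big|\le\frac43\Big(\frac23\Big)^NMS .
\]
Also $|Q(t)|\le C''\max_j|g_e(\zeta_j)|$, with $C''$ depending only on $\Omega,K,R$ and the points. By \eqref{MS},
\[
S\le MC''\max_j|g_e(\zeta_j)|+\tfrac43(\tfrac23)^NM^2S .
\]
If $C_1$ is large, the last term is at most $S/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} in case {\rm(b)}]
By \eqref{weyl} there are at most $C_2(1+R)^{d/2}$ eigenvalues in $\{|\l|\le R\}$, where $C_2=C_2(\Omega,K)$. Take $C_0=C_1+C_2$. Then $g_e$ vanishes at enough points to apply Proposition \ref{doubling}, so $\Theta_e=0$. By \eqref{base} the direction $e$ is undistorted. We conclude with Lemma \ref{flux} and Proposition \ref{rigid}.
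\end{proof}

\section{Approximate cloaks}

In this section the constants, including those in $O(\cdot)$, do not depend on the medium. All functions are real.

\begin{proof}[Proof of Theorem \ref{cloak}]
\emph{Step 1: one direction.} Fix $e\in\E$. Let $W=W_e$ be the minimizer at $\l_1$ from Proposition \ref{var}(ii), and let $Y=e\cdot X^W$. Since $\delta_e\le C\e$, formula \eqref{delta} gives $\mathcal R_e(W,\l_0)\le C\e$.

For $j=0,1$ write $\l_j=-\mu_j^2$. By \eqref{rem}, the solutions with boundary values $e^{\pm\mu_jx\cdot e}$ have the form $WF$, where
\[
F=e^{\pm\mu_jY+z},\qquad\|\nabla z\|_W^2\le C\e ,
\]
and $z=0$ if $j=1$. For $\varphi\in\T$, identity \eqref{ground} with $G=\varphi/F$ reads
\[
\begin{aligned}
\langle\Lambda^{\l_j}e^{\pm\mu_jx\cdot e},\varphi e^{\mp\mu_jx\cdot e}\rangle={}&A(\varphi)\pm\mu_jJ_e(\varphi)+\l_j\int_\Omega\Theta_e\varphi\\
&+\int_\Omega W^2\sigma\nabla z\cdot(\nabla\varphi\mp2\mu_j\varphi\nabla Y-\varphi\nabla z).
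\end{aligned}
\]
The left side equals $\pm\mu_j\int_{\p\Omega}\varphi\,e\cdot\nu+O(\e\|\varphi\|_{H^{1/2}(\p\Omega)})$. Subtracting the two identities with $j=1$ gives $\tilde J_e(\varphi)=O(\e\|\varphi\|_{H^{1/2}(\p\Omega)})$. With $\varphi=Y$ this shows that $\|\nabla Y\|_W\le C$. Since $\l_0\ne\l_1$, we can solve for the other two terms as well:
\begin{equation}\label{three}
\begin{aligned}
|A(\varphi)|+|\tilde J_e(\varphi)|+\Big|\int_\Omega\Theta_e\varphi\Big|\le{}&C\sqrt\e\,\big(\|\nabla\varphi\|_W+\|\varphi\nabla Y\|_W\big)\\
&+C\e\big(\|\varphi\|_\infty+\|\varphi\|_{H^{1/2}(\p\Omega)}\big).
\end{aligned}
\end{equation}
Put $\tn\varphi=\|\nabla\varphi\|_W+\|\varphi\|_\infty+\|\varphi\|_{H^{1/2}(\p\Omega)}$. Then
\begin{equation}\label{crude}
|A(\varphi)|+|\tilde J_e(\varphi)|+\Big|\int_\Omega\Theta_e\varphi\Big|\le C\sqrt\e\,\tn\varphi ,
\end{equation}
and the choice $\varphi=1$ gives $\int_\Omega W^2\rho\le C$.

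For $\varphi\in\T_0$, testing \eqref{X} with $\varphi^2Y$ gives
\begin{equation}\label{cacc}
\|\varphi\nabla Y\|_W\le2\|Y\|_\infty\|\nabla\varphi\|_W\le C\|\nabla\varphi\|_W .
\end{equation}
So \eqref{three} implies
\begin{equation}\label{fine}
|A(\varphi)|+\Big|\int_\Omega\Theta_e\varphi\Big|\le C\sqrt\e\,\|\nabla\varphi\|_W+C\e\|\varphi\|_\infty,\qquad\varphi\in\T_0 .
\end{equation}

\emph{Step 2: a common amplitude.} From now on $W=W_{e_1}$ and $X=X^W$. We mark with a prime the objects of Step 1 for another direction $e\in\E$. Let $U$ be the solution at the energy $\l_1$ with boundary value $1$. Since each amplitude is $(u_+u_-)^{1/2}$, the comparison principle gives
\begin{equation}\label{U}
C^{-1}U\le W,\,W'\le CU .
\end{equation}
So $r=W'/W$ is bounded above and below by constants, $r-1\in\T_0$, and the two weighted norms are equivalent. By \eqref{ground},
\[
\|\nabla r\|_W^2=A'\big((r-1)/r\big)-A\big(r(r-1)\big).
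\]
Hence $\|\nabla r\|_W^2\le C\e$ by \eqref{fine}. Now \eqref{cacc}, and then \eqref{fine} with $\varphi=(r-1)^2$, give
\[
\|(r-1)\nabla Y'\|_W^2+\int_\Omega W^2\rho\,(r-1)^2\le C\e .
\]
Test the equations of $X_e$ and $Y'$ with $w=X_e-Y'\in H^1_0$. This yields
\[
\|\nabla w\|_W^2=\int_\Omega W^2(r^2-1)\,\sigma\nabla Y'\cdot\nabla w,
\]
so $\|\nabla w\|_W\le C\sqrt\e$. By the Cauchy--Schwarz inequality,
\[
\|\Theta_e-\Theta'_e\|_{L^1}\le C\sqrt\e,\qquad|J_e(\varphi)-J'_e(\varphi)|\le C\sqrt\e\,\|\nabla\varphi\|_W .
\]
Thus \eqref{crude} holds for the single pair $(W,X)$ and all $e\in\E$. By polarization it holds with any entry $\Theta_{ij}$ in place of $\Theta_e$. Moreover $\|\nabla X_i\|_W\le C$, so that
\[
\tn{\varphi f(X)}\le C\|f\|_{C^1(B)}\tn\varphi .
\]

\emph{Step 3: conclusion.} Given $p\in C^2(B)$, let $P(y)=\int_0^{y_1}p(t,y_2,\dots,y_d)\,dt$. By the chain rule,
\[
\int_\Omega W^2\rho\,p(X)=J_1(P(X))-\sum_j\int_\Omega\Theta_{1j}\,\p_jP(X).
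\]
By \eqref{crude}, the right side equals $\int_{\p\Omega}P\nu_1+O(\sqrt\e\|p\|_{C^2})$, and $\int_{\p\Omega}P\nu_1=\int_\Omega p$. Together with the bound for $\int_\Omega\Theta_{ij}\,p(X)$, this proves (i).

For (ii) we normalize $\|f\|_{C^3}=\|h\|_{C^3}=1$. From \eqref{chain} and \eqref{crude},
\begin{equation}\label{approx}
E_\l(Wf(X),W\varphi)=\int_{\p\Omega}\varphi\,\p_\nu f+O(\sqrt\e\,\tn\varphi),\qquad\varphi\in\T,
\end{equation}
and the same holds with $h$ in place of $f$. Since $\l\le\l_1$, $U$ is a supersolution at the energy $\l$. Hence $|u|\le U\le CW$ by \eqref{U}. So $v\in\T_0$ and $\|v\|_\infty\le C$. Using \eqref{ground} and the equation for $u$,
\[
\|\nabla v\|_W^2+|\l|\int_\Omega W^2\rho\,v^2=E_\l(Wv,Wv)-A(v^2)=-E_\l(Wf(X),Wv)-A(v^2).
\]
By \eqref{approx} and \eqref{crude}, the right side is at most $C\sqrt\e\,(1+\|\nabla v\|_W)$. This proves the first estimate in (ii), and shows that $\tn v\le C$. Finally,
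\[
\langle\Lambda^\l f,h\rangle=E_\l(Wf(X),Wh(X))+E_\l(Wh(X),Wv),
\]
and two applications of \eqref{approx} give the second estimate.
\end{proof}

The variational formula also limits how well a medium of given contrast can hide a change of density.

\begin{Cor}\label{contrast}
Let $\l_0<\l_1<0$, $K\ge1$, and let $\omega\subset\Omega$ be measurable. Consider media $m=(\sigma,\rho,0)$ and $\tilde m=(\sigma,\rho+1_\omega,0)$ with $\sigma\ge K^{-1}I$. Then, for every direction $e$,
\[
\eta:=\max\{|g_e(\l_1)|,\ |\tilde g_e(\l_0)|,\ |\tilde g_e(\l_1)|\}\ge c\,|\omega|/K,
\]
where $c>0$ depends only on $\Omega$, $\l_0$ and $\l_1$.
\end{Cor}

\begin{proof}
Let $W$ be the minimizer for $\tilde m$ at $\l_1$. Using it as a competitor for $m$ gives $g_e(\l_1)\le\tilde g_e(\l_1)+\l_1\int_\omega W^2$. Hence $\int_\omega W^2\le C\eta$. Next apply \eqref{delta} to $\tilde m$ with $\l_2=0$. Since $\tilde g_e(0)=0$, we get $\int_\Omega|\nabla W|_\sigma^2\le C\eta$. By Poincar\'e's inequality, $\int_\Omega(W-1)^2\le CK\eta$. Therefore
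\[
|\omega|\le2\int_\omega W^2+2\int_\Omega(W-1)^2\le CK\eta .\qedhere
\]
\end{proof}

\section{$G$-convergence to the vacuum}

Here $q=0$. We use the following standard facts (\cite{D}, \cite[Chapter 5]{JKO}). The media of $\A_K$ with $q=0$ form a compact metrizable space under $G$-convergence. Suppose also that $\sigma_n$ $G$-converges to $\sigma$, that $u_n\to u$ weakly in $H^1$, and that $\nabla\cdot\sigma_n\nabla u_n$ converges strongly in $H^{-1}$. Then $\sigma_n\nabla u_n\to\sigma\nabla u$ weakly in $L^2$.

A bi-Lipschitz map $F$ of $\overline\Omega$ onto itself which fixes $\p\Omega$ induces an isomorphism $u\mapsto u\circ F^{-1}$ of $H^1$. It preserves traces and carries the forms $E_\l$ of $m$ to those of $F_*m=(F_*\sigma,F_*\rho,0)$. Hence $F_*$ preserves the Dirichlet to Neumann maps and, for fixed $F$, $G$-convergence.

\begin{Lemma}\label{weak}
Let $m_n\in\A_K$ $G$-converge to $m$, and let $\l$ not be an eigenvalue of $m$. Then $\Lambda_n^\l$ is defined for large $n$, and $\Lambda^\l_n\varphi\to\Lambda^\l\varphi$ weakly for each $\varphi\in H^{1/2}(\p\Omega)$.
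\end{Lemma}

\begin{proof}
Let $u_n$ be solutions at the energy $\l$ with bounded traces and bounded $L^2$ norms. They are bounded in $H^1$. Along a subsequence, $u_n\to u$ weakly in $H^1$ and strongly in $L^2$. Then $\rho_nu_n\to\rho u$ weakly in $L^2$, and so strongly in $H^{-1}$. Thus the fluxes converge weakly, $u$ solves the limit equation, and the Neumann data converge weakly.

If we had $\|u_n\|_{L^2}=1$ with traces tending to zero, the limit $u$ would be an eigenfunction of $m$. Therefore $\l$ is not an eigenvalue of $m_n$ for large $n$, and the solutions with trace $\varphi$ are bounded in $L^2$. The limit Dirichlet problem has a unique solution, so the whole sequence converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
Let $\mathcal F$ be the set of maps allowed in (ii). They send $\A_K$ into $\A_{K'}$ with $K'=K^{d+3}$. Thus (ii) implies (iii) by Lemma \ref{weak}. Since $\Sigma$ contains no eigenvalue of $m_0$, (iii) implies (i).

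Assume (i). Let $d_G$ be a metric for $G$-convergence on $\A_{K'}$. It is enough to show that
\[
\eta_n=\inf_{F\in\mathcal F}d_G(F_*m_n,m_0)\to0 .
\]
Suppose not. After passing to a subsequence, $\eta_n\ge\eta>0$ and $m_n$ $G$-converges to some $m=(\sigma,\rho,0)\in\A_K$. By Lemma \ref{weak}, $m$ is transparent in all directions of $\E$ at every $\l\in\Sigma$ which is not one of its eigenvalues. Note that $\ell(m)\ge K^{-2}\ell(m_0)$. So Theorem \ref{main} applies, to $\Sigma\cup\{0\}$ in case (a) or to $\Sigma$ in case (b). It gives a map $X$ with $X_*m=m_0$.

Since $DX\,\sigma\,DX^t=\rho I$, the singular values of $DX$ lie in $[K^{-1},K]$. The extension of $X$ by the identity is therefore $K$-bi-Lipschitz on $\R^d$, and $X\in\mathcal F$. But $X_*m_n$ $G$-converges to $X_*m=m_0$, which contradicts $\eta_n\ge\eta$.
\end{proof}

\begin{thebibliography}{GKLU}

\bibitem[AC]{AC} G. Alessandrini, E. Cabib, \emph{EIT and the average conductivity}, J. Inverse Ill-Posed Probl. 16 (2008).

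\bibitem[ALP]{ALP} K. Astala, M. Lassas, L. P\"aiv\"arinta, \emph{Calder\'on's inverse problem for anisotropic conductivity in the plane}, Comm. Partial Differential Equations 30 (2005).

\bibitem[BK]{BK} M. Belishev, Y. Kurylev, \emph{To the reconstruction of a Riemannian manifold via its spectral data (BC-method)}, Comm. Partial Differential Equations 17 (1992).

\bibitem[CV]{CV} F. Cakoni, M. Vogelius, \emph{Transmission eigenvalues and non-scattering}, arXiv:2602.06250.

\bibitem[CMW]{CMW} M. Cassier, G. Milton, A. Welters, \emph{Broadband quasistatic passive cloaking: bounds and limitations in the near-field regime}, arXiv:2601.02169.

\bibitem[CHLX]{CHLX} L. Chesnel, H. Haddar, H. Li, J. Xiao, \emph{Examples of non-scattering inhomogeneities}, arXiv:2406.17527.

\bibitem[COV]{COV} C. Conca, R. Orive, M. Vanninathan, \emph{On Burnett coefficients in periodic media}, J. Math. Phys. 47 (2006).

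\bibitem[D]{D} G. Dal Maso, \emph{An Introduction to $\Gamma$-Convergence}, Birkh\"auser, 1993.

\bibitem[DV]{DV} M. Donsker, S. Varadhan, \emph{On a variational formula for the principal eigenvalue for operators with maximum principle}, Proc. Nat. Acad. Sci. USA 72 (1975).

\bibitem[FKR]{FKR} D. Faraco, Y. Kurylev, A. Ruiz, \emph{$G$-convergence, Dirichlet to Neumann maps and invisibility}, arXiv:1311.5466.

\bibitem[Fu]{Fu} B. Fuglede, \emph{Harmonic morphisms between Riemannian manifolds}, Ann. Inst. Fourier 28 (1978).

\bibitem[GT]{GT} D. Gilbarg, N. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem[GKLU]{GKLU} A. Greenleaf, Y. Kurylev, M. Lassas, G. Uhlmann, \emph{Approximate quantum and acoustic cloaking}, J. Spectr. Theory 1 (2011).

\bibitem[GLU]{GLU} A. Greenleaf, M. Lassas, G. Uhlmann, \emph{On nonuniqueness for Calder\'on's inverse problem}, Math. Res. Lett. 10 (2003).

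\bibitem[Ho]{Ho} C. Holland, \emph{A minimum principle for the principal eigenvalue for second-order linear elliptic equations with natural boundary conditions}, Comm. Pure Appl. Math. 31 (1978).

\bibitem[HV]{HV} N. Hovsepyan, M. Vogelius, \emph{Scattering of plane waves}, arXiv:2509.19716.

\bibitem[JKO]{JKO} V. Jikov, S. Kozlov, O. Oleinik, \emph{Homogenization of Differential Operators and Integral Functionals}, Springer, 1994.

\bibitem[Li]{Lin} Y.-H. Lin, \emph{The anisotropic Calder\'on problem: rigidity near the Euclidean metric}, arXiv:2609.17261.

\bibitem[MS]{MS} S. Mu\~noz-Thon, P. Stefanov, \emph{Local rigidity of conformally Euclidean metrics for the anisotropic Calder\'on problem}, arXiv:2609.13400.

\bibitem[Na]{Na} G. Nadin, \emph{The effect of the Schwarz rearrangement on the periodic principal eigenvalue of a nonsymmetric operator}, SIAM J. Math. Anal. 41 (2010).

\bibitem[ORS]{ORS} L. Oksanen, Rakesh, M. Salo, \emph{Rigidity in fixed angle inverse scattering for Riemannian metrics}, preprint, 2024.

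\bibitem[O1]{O1} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, 2026.

\bibitem[O2]{O2} OpenAI, \emph{Nonuniqueness for bounded measurable scalar conductivities in three dimensions}, preprint, 2026.

\bibitem[PSS]{PSS} J. Pendry, D. Schurig, D. Smith, \emph{Controlling electromagnetic fields}, Science 312 (2006).

\bibitem[Ri]{Ri} S. Rickman, \emph{Quasiregular Mappings}, Springer, 1993.

\bibitem[V1]{V1} J. V\"ais\"al\"a, \emph{Discrete open mappings on manifolds}, Ann. Acad. Sci. Fenn. Ser. A I 392 (1966).

\bibitem[V2]{V2} J. V\"ais\"al\"a, \emph{Lectures on $n$-Dimensional Quasiconformal Mappings}, Lecture Notes in Math. 229, Springer, 1971.

\end{thebibliography}

\end{document}
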